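\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{Theorem}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\Fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Dil}{Dil}

\begin{document}

\title{Counting conjugacy classes of the same type in hyperbolic groups}
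\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Mirzakhani's curve counting theorem to $\Out(G)$-orbits of conjugacy classes, for every torsion-free one-ended hyperbolic group $G$ whose JSJ surfaces are orientable. We also count the outer automorphisms of such a group, and we determine which orbits grow polynomially in an arbitrary torsion-free hyperbolic group. The asymptotic formulas come from an equidistribution theorem in the space of geodesic currents of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact orientable hyperbolic surface other than a pair of pants, and let $h(\Sigma)$ be the dimension of its space of measured laminations. Mirzakhani \cite{Mir1,Mir2} proved that for every non-peripheral closed geodesic $\gamma_0$ there is $c>0$ with
\begin{equation}\label{eq:Mir}
\lim_{L\to\infty}\frac{\#\{\gamma\in\Map(\Sigma)\cdot\gamma_0\mid \ell(\gamma)\le L\}}{L^{h(\Sigma)}}=c .
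\end{equation}
Erlandsson and Souto \cite{ES} obtained this from an equidistribution theorem for geodesic currents, which allows many other lengths, such as word length \cite{EPS}. There are versions for orientable orbifolds \cite{ES2}, for arcs \cite{Bell,Trin}, and for lattice points in Thurston's metric \cite{RS}.

When $\Sigma$ is closed, \eqref{eq:Mir} is a statement about the group $G=\pi_1(\Sigma)$: it counts the conjugacy classes of length at most $L$ in an $\Out(G)$-orbit. The same question can be asked for any hyperbolic group. In free groups of rank at least three, the orbit of a primitive element grows exponentially, at a rate found by Puder and Wu \cite{PW}. For one-ended $G$, Dente-Byron and Perin \cite[Lemma 4.14]{DP} gave a polynomial upper bound for the orbit of a simple closed curve lying on a surface of the JSJ decomposition. To our knowledge, no asymptotic formula was known for general classes in such groups. Our goal is to prove one.

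A \emph{multiclass} $\gamma$ is a finite tuple of non-trivial conjugacy classes of $G$ with positive weights. It defines a point $\eta_\gamma$ in the space $\CC(G)$ of geodesic currents. If $G$ is torsion-free and one-ended, we attach to $\gamma$ the integer
\begin{equation}\label{eq:d}
d(\gamma)=\sum_{v\text{ active}}h(\Sigma_v)+\sum_{w}\tau_w(\gamma).
\end{equation}
The first sum runs over the JSJ surfaces that $\gamma$ meets essentially. The second runs over the cyclic vertices, and $\tau_w(\gamma)$ is the number of independent twists at $w$ that move $\gamma$. For a finite index subgroup $\Gamma$ of $\Out(G)$, consider the measures
\[
\nu^\Gamma_{\gamma_0,L}=\frac1{L^{d(\gamma_0)}}\sum_{\gamma\in\Gamma\cdot\gamma_0}\delta_{\frac1L\eta_\gamma}
\]
on $\CC(G)$. Our main result is that they equidistribute.

\begin{named}{Theorem \ref{Main}}
Let $G$ be a torsion-free one-ended hyperbolic group whose JSJ surfaces are orientable, and let $\Gamma<\Out(G)$ have finite index. For every multiclass $\gamma_0$ there is $\Fc^\Gamma(\gamma_0)>0$ such that, in the weak* topology,
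\[
\lim_{L\to\infty}\nu^\Gamma_{\gamma_0,L}=\Fc^\Gamma(\gamma_0)\cdot\Fm^\Gamma_{\gamma_0}.
\]
\end{named}

\begin{rmq}
The measure $\Fm^\Gamma_{\gamma_0}$ is explicit. It is built from the Thurston measures of the active surfaces and the measures $s^{\tau_w-1}ds$ on the rays spanned by the cyclic vertex groups. The precise definitions are in Section \ref{sec:JSJ}.
\end{rmq}

The analogue of \eqref{eq:Mir} follows.

\begin{named}{Corollary \ref{Count}}
Let $G$, $\Gamma$ and $\gamma_0$ be as in Theorem \ref{Main}. For every positive, continuous and homogeneous function $F$ on $\CC(G)$,
\[
\lim_{L\to\infty}\frac{\#\{\gamma\in\Gamma\cdot\gamma_0\mid F(\eta_\gamma)\le L\}}{L^{d(\gamma_0)}}=\Fc^\Gamma(\gamma_0)\cdot\Fm^\Gamma_{\gamma_0}(\{F\le1\})\in(0,\infty).
\]
The limit also exists and is positive for the word length in any finite generating set, and for the translation length in any geometric action.
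\end{named}

In contrast with surfaces, the exponent depends on the orbit and can be odd. For example, glue three one-holed tori along their boundary circle. In the fundamental group of this complex, the exponent is $2$ for a non-peripheral curve in one torus, $5$ for a class that crosses exactly two of the tori, and $8$ for a class that crosses all three.

We can also count the automorphisms themselves. Let $D(G)$ be the sum of the numbers $h(\Sigma_v)$ over all JSJ surfaces, plus the number of edges of the JSJ graph, minus its number of cyclic vertices. Theorem \ref{Auto} shows that, for $G$ as above and any finite generating set $S$, there is $c>0$ with
\[
\#\{\Phi\in\Out(G)\mid \text{some }\phi\in\Phi\text{ has }|\phi(s)|_S\le L\text{ for all }s\in S\}\sim c\,L^{D(G)}.
\]
The same theorem extends the Rafi--Souto lattice point asymptotics to these groups. Finally, Theorem \ref{Dicho} treats every torsion-free hyperbolic group that is not free of rank at most two. The orbit of a non-trivial class grows at most polynomially if the class meets a one-ended free factor, and exponentially otherwise.

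\begin{rmq}
Orientability cannot simply be dropped from Theorem \ref{Main}, because \eqref{eq:Mir} already fails for non-orientable surfaces \cite{Gen,Mag}. When such surfaces occur we only prove a polynomial upper bound. We do not treat groups with torsion.
\end{rmq}

Section 2 collects what we need about currents and JSJ decompositions. In Section 3 we cut a multiclass into arcs and powers of cyclic generators, and we show that an orbit is, up to bounded error, a product of orbits of arcs with a lattice. The arcs are counted by the method of Bell \cite{Bell} and Trin \cite{Trin}. Section 4 reassembles the pieces and proves Theorem \ref{Main}. Section 5 contains the applications.

\section{Geodesic currents and JSJ decompositions}

Throughout, $G$ is a non-elementary torsion-free hyperbolic group. We use standard facts on hyperbolic spaces freely; see \cite{CDP}.

\subsection{Background}\label{sec:back}

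A \emph{geodesic current} is a $G$-invariant Radon measure on the space of unordered pairs of distinct points of $\partial G$. A \emph{test function} is a continuous compactly supported function on this space, viewed as a symmetric function of two variables. With the weak* topology, $\CC(G)$ is a locally compact metrizable cone with compact projectivization \cite{Bon}. Hence a continuous homogeneous function that is \emph{positive}, meaning positive on non-zero currents, has compact sublevel sets.

An element $g\ne1$ with fixed points $g^\pm\in\partial G$ defines the current
\[
\eta_g(f)=\sum_{h\in G/\langle g\rangle}f(hg^-,hg^+).
\]
It depends only on the conjugacy class of $g$, and $\eta_{g^k}=|k|\eta_g$. For a multiclass $\gamma$ with components $g_1,\dots,g_k$ and weights $r_1,\dots,r_k$, put $\eta_\gamma=\sum r_j\eta_{g_j}$. The group $\Out(G)$ acts on multiclasses component by component, keeping the order and the weights.

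Let $G$ act \emph{geometrically} on $X$, that is, properly and cocompactly by isometries on a proper geodesic space. Write $|x-y|$ for the distance. The stable length $\|g\|_X=\lim|x-g^nx|/n$ extends to a positive, continuous and linear function on $\CC(G)$ \cite[Theorem 1.5]{EPS}. It differs from the translation length $\inf_x|x-gx|$ by a bounded amount.

If $H<G$ is a non-elementary quasiconvex subgroup, define $\iota:\CC(H)\to\CC(G)$ by
\[
(\iota\lambda)(f)=\sum_{g\in G/H}\lambda(f\circ g).
\]
For a given $f$, quasiconvexity implies that only finitely many cosets can contribute. So $\iota$ is continuous and linear. It sends non-zero currents to non-zero currents, and it sends the current of $h\in H$ to $\eta_h$.

For a compact surface we write $\CC(\Sigma)=\CC(\pi_1\Sigma)$, and we identify weighted multicurves with their currents. We will use the following theorem; see \cite[Chapter 8]{ES}, and also \cite[Theorem 1.2]{ES2} with the comments following it.

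\begin{theo}[Erlandsson--Souto]\label{ES}
Let $\Sigma$ be a compact connected orientable surface with $\chi(\Sigma)<0$, other than a pair of pants. Let $\Gamma<\Map(\Sigma)$ have finite index, and let $\lambda_0\neq0$ be a weighted multicurve without peripheral components. Then $L^{-h(\Sigma)}\sum_{\lambda\in\Gamma\cdot\lambda_0}\delta_{\lambda/L}$ converges weak* on $\CC(\Sigma)$ to a positive multiple of the Thurston measure $\Fm^\Sigma_{Thu}$.
\end{theo}

The Thurston measure is invariant under homeomorphisms and homogeneous of degree $h(\Sigma)$.

\subsection{Cutting a current into segments}

Fix a geometric action on $X$ and a point $o\in X$. A sequence $(q_j)_{j\in\Z}$ in $X$ is \emph{$R$-aligned} if the Gromov products satisfy $(q_i|q_l)_{q_j}\le R$ for all $i\le j\le l$. Up to changing $R$, this means that every geodesic $[q_i,q_l]$ passes within $R$ of $q_j$.

Alignment is preserved, with controlled constants, by quasi-isometric embeddings, by repeating terms, and by moving terms a bounded distance. By the local-to-global principle, a sequence is uniformly aligned if the products $(q_{j-1}|q_{j+1})_{q_j}$ are bounded and the distances $|q_j-q_{j+1}|$ are large enough in terms of that bound.

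Let $f$ be a test function and $\overline X=X\cup\partial X$. By Tietze's theorem, $f$ extends to a symmetric continuous function $\bar f$ on $\overline X\times\overline X$ that vanishes near the diagonal. There is then $R_f$ such that $\bar f(x,y)\ne0$ forces every geodesic $[x,y]$ to meet the ball $B(o,R_f)$. For $x,y\in X$ put
\[
\langle x,y\rangle_f=\sum_{h\in G}\bar f(hx,hy).
\]
This is a finite sum. It is symmetric, $G$-invariant, and of size $O(|x-y|+1)$.

\begin{lem}\label{Cut}
Let $(q_j)$ be $R$-aligned, with $q_{j+k}=gq_j$ for some $g\neq1$ and $k\ge1$. Put $S=\sum_{j=0}^{k-1}|q_j-q_{j+1}|$. Then $S-2Rk\le\|g\|_X\le S$. Moreover, for every test function $f$ and every $\eps>0$, there is $C=C(f,\eps,R,k)$ such that
\[
\Big|\eta_g(f)-\sum_{j=0}^{k-1}\langle q_j,q_{j+1}\rangle_f\Big|\le\eps S+C .
\]
\end{lem}

\begin{proof}
Alignment says that
\begin{equation}\label{eq:al}
|q_i-q_l|\ge|q_i-q_j|+|q_j-q_l|-2R\qquad(i\le j\le l).
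\end{equation}
Iterating this gives the first claim. For the second, unfold the sums over $G$. The difference to be estimated becomes $\sum_{h\in G/\langle g\rangle}\mathcal E(h)$, where
\[
\mathcal E(h)=\lim_{l\to\infty}\bar f(hq_{-l},hq_l)-\sum_{j\in\Z}\bar f(hq_j,hq_{j+1}).
\]
Put $y=h^{-1}o$, and let $\sigma=\bigcup[q_j,q_{j+1}]$ be a $g$-invariant broken geodesic. A geodesic $[q_{-l},q_l]$ passes near each intermediate $q_j$, so it lies in a uniform neighborhood of $\sigma$. Hence there is $R_1\ge R_f$ such that $\mathcal E(h)=0$ unless $y$ is within $R_1$ of $\sigma$. This leaves at most $C_1(S+k)$ cosets, where $C_1$ depends only on $R_1$.

Suppose that $x\in[q_i,q_{i+1}]$ and $x'\in[q_j,q_{j+1}]$ are both within $R_1$ of $y$, with $i<j$. For $i<l\le j$, three applications of \eqref{eq:al} give $|x-q_l|\le|x-x'|+6R$. So
\begin{equation}\label{eq:near}
q_{i+1},\dots,q_j\in B(y,R_2),\qquad R_2=3R_1+6R.
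\end{equation}
The sequence consists of $k$ orbits of $\langle g\rangle$, and $G$ acts properly and cocompactly. Therefore \eqref{eq:near} bounds $j-i$. So $\mathcal E(h)$ has boundedly many non-zero terms and is uniformly bounded.

Fix $\rho>R_2$. The number of cosets for which $y$ is within $\rho$ of some $q_j$ is bounded in terms of $\rho$ and $k$. These cosets contribute a constant.

For every other coset, \eqref{eq:near} shows that $y$ is within $R_1$ of exactly one segment $[q_j,q_{j+1}]$. For large $l$, \eqref{eq:al} then shows that both $(q_{j+1}|q_l)_y$ and $(q_j|q_{-l})_y$ are at least $\rho-2R_1-R$. By uniform continuity of $\bar f$, we get $|\mathcal E(h)|\le\eps/C_1$ if $\rho$ was chosen large enough. These cosets contribute at most $\eps(S+k)$.
\end{proof}

\subsection{Cutting the group}\label{sec:JSJ}

Suppose now that $G$ is one-ended. If $G$ is the fundamental group of a closed surface, we regard it as a graph of groups with one surface vertex and no edges. Otherwise, let $T$ be Bowditch's JSJ tree \cite{Bow}; see also \cite[Section 5]{Lev}. It is $\Aut(G)$-invariant, the graph $T/G$ is finite, and the following hold.

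\begin{enumerate}
\item[(J1)] Edge stabilizers are infinite cyclic and vertex stabilizers are quasiconvex. Each edge joins a \emph{cyclic} vertex to a non-cyclic one. The stabilizers of cyclic vertices are pairwise distinct maximal cyclic subgroups.
\item[(J2)] A non-cyclic vertex $v$ is either \emph{rigid} or a \emph{surface vertex}. In the second case $G_v=\pi_1(\Sigma_v)$ for a compact surface with $\chi(\Sigma_v)<0$. The incident edges of $T/G$ correspond bijectively to the boundary components, and the edge groups are the boundary subgroups.
\end{enumerate}
We count pairs of pants as rigid. Let $E$ be the set of edges of $T/G$, let $W$ be its set of cyclic vertices, and let $E_v$ be the set of edges at a vertex $v$.

We realize the decomposition by a finite complex $Y$. For $w\in W$, take an oriented circle $c_w$ with a base point. For a surface vertex, take $Y_v=\Sigma_v$, with a hyperbolic metric with geodesic boundary. For a rigid vertex, let $Y_v$ be a finite complex with fundamental group $G_v$, with one annulus attached along a generator of each incident edge group.

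In both cases each $e\in E_v$ gives a collared boundary circle $b_e\subset Y_v$. We glue it to the corresponding $c_w$ by a covering map of degree $m_e\ge1$. This orients $b_e$, and we choose a point $p_e\in b_e$ above the base point of $c_w$. From now on $X$ is the universal cover of $Y$, with a length metric lifted from $Y$, and $\|\cdot\|=\|\cdot\|_X$.

The lifts of the circles $c_w$ are called \emph{walls}. They are uniform quasi-geodesics, indexed by the cyclic vertices of $T$. By (J1), distinct walls have no common endpoint at infinity, and each $\widetilde Y_v$ embeds quasi-isometrically in $X$. If a cyclic vertex of $T$ lies between two others, its wall separates their walls.

For a surface vertex, let $P_v$ be the mapping class group of $\Sigma_v$ relative to the boundary. For a rigid vertex, let $P_v=\Z^{E_v}$, acting by Dehn twists in the collars. The group $P=\prod P_v$ acts on $Y$ up to isotopy, and it contains the central subgroup $\Z^E$ of collar twists. We use the following result of Sela \cite{Sela} and Levitt \cite[Theorem 1.1 and Sections 3--5]{Lev}.

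\begin{enumerate}
\item[(J3)] The image of $P$ in $\Out(G)$ has finite index. The image of $\Z^E$ has rank $|E|-|W|$.
\end{enumerate}

We can now define the exponent and the limit measure of a multiclass $\gamma$. A surface vertex $v$ is \emph{active} if some component of $\gamma$ is conjugate to a non-peripheral element of $G_v$, or has an axis in $T$ through a lift of $v$.

For $w\in W$, form a graph with vertex set $E_w$. Join $e$ to $e'$ if the axis of some component enters a lift of $w$ by a lift of $e$ and leaves it by a lift of $e'$. Let $\tau_w=\tau_w(\gamma)$ be $|E_w|$ minus the number of components of this graph. This completes the definition \eqref{eq:d}.

Write $\iota_v:\CC(\Sigma_v)\to\CC(G)$ for the map of Section \ref{sec:back}. Let $\Fm_\gamma$ be the push-forward of
\[
\prod_{v\text{ active}}\Fm_{Thu}^{\Sigma_v}\ \times\prod_{w:\,\tau_w>0}s_w^{\tau_w-1}\,ds_w\qquad(s_w\ge0)
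\]
by the proper map $((\lambda_v),(s_w))\mapsto\sum\iota_v\lambda_v+\sum s_w\eta_{c_w}$. It is a non-zero Radon measure, homogeneous of degree $d(\gamma)$. If $d(\gamma)=0$, it is the Dirac mass at $0$.

Automorphisms preserve $T$ and induce homeomorphisms between the surfaces. So $d(\Phi\gamma)=d(\gamma)$ and $\Phi_*\Fm_\gamma=\Fm_{\Phi\gamma}$ for all $\Phi\in\Out(G)$. There are only finitely many measures $\Fm_\gamma$. We define $\Fm^\Gamma_{\gamma_0}$ as the sum of the distinct ones with $\gamma\in\Gamma\cdot\gamma_0$.

\section{Counting arcs and twists}

In this section we describe an orbit by arcs in the pieces $Y_v$ and by exponents on the circles $c_w$. Cutting along the JSJ decomposition is also used in \cite{CHHL}, to study the iterates of a single automorphism. Orientability is not assumed before Theorem \ref{Pieces}.

\subsection{Arcs and winding numbers}

A \emph{based arc} of $Y_v$ is a path $a$ from some $p_e$ to some $p_{e'}$, up to homotopy with fixed endpoints, that is not a power of $b_e$. Its lifts join distinct walls. An \emph{arc} is a class of based arcs under $a\sim b_e^s\,a\,b_{e'}^t$. The pair $(s,t)$ relating two equivalent based arcs is unique, because distinct walls have stabilizers with trivial intersection.

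Choose a \emph{standard representative} $\bar\alpha$ of each arc $\alpha$. In a rigid piece the choice is arbitrary. In a surface, take the orthogeodesic. Join the base points to its two feet by positively oriented boundary segments that are shorter than a full turn.

Each based arc $a$ in the class $\alpha$ can then be written uniquely as
\[
a=b_e^{\,\omega^-(a)}\;\bar\alpha\;b_{e'}^{-\omega^+(a)} .
\]
We call $\omega^-(a)$ and $\omega^+(a)$ the \emph{winding numbers} of its two ends. With the appropriate sign convention, the twist in the collar of $b_e$ adds $1$ to the winding number of every end on $b_e$.

The next lemma says that all ends on one boundary circle wind together. Its proof is the ordering argument behind the fractional Dehn twist coefficient \cite{HKM}.

\begin{lem}\label{Wind}
Fix two ends of based arcs $a,a'$ that lie on the same circle $b_e$. The difference between the winding numbers of the corresponding ends of $\phi a$ and $\phi a'$ is bounded independently of $\phi\in P$.
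\end{lem}

\begin{proof}
In a rigid piece the difference is constant. In a surface we have $\omega^+(a)=\omega^-(a^{-1})$, so we may assume that both ends are initial.

Fix a lift $\tilde p$ of $p_e$ on a boundary line $\beta$ of $\widetilde\Sigma_v\subset\mathbb H^2$. Let $b$ be the deck transformation that translates $\beta$ by the length $\ell$ of $b_e$. The other boundary lines are linearly ordered by their position on the circle at infinity. We choose the direction of the order so that $b$ moves them upwards.

For such a line $\beta'$, let $x(\beta')$ be the signed distance from $\tilde p$ to the foot on $\beta$ of the common perpendicular. The function $x$ is increasing. Indeed, if $\beta$ is the imaginary axis and $\beta'$ has endpoints $0<t_1<t_2$, the foot is at height $\sqrt{t_1t_2}$. We also have $x(b\beta')=x(\beta')+\ell$. If the lift of $a$ from $\tilde p$ ends on $\beta_a$, then $\omega^-(a)=\lfloor x(\beta_a)/\ell\rfloor$.

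Choose $k$ with $b^{-k}\beta_a<\beta_{a'}<b^k\beta_a$. The lift of $\phi$ fixing $\tilde p$ fixes $\beta$ pointwise. So it commutes with $b$ and preserves the order. Hence $b^{-k}\beta_{\phi a}<\beta_{\phi a'}<b^k\beta_{\phi a}$, which gives $|\omega^-(\phi a)-\omega^-(\phi a')|\le k$.
\end{proof}

Following Bell \cite{Bell} and Trin \cite{Trin}, we associate to an arc $\alpha$ of $\Sigma_v$ the closed curve
\[
I(\alpha)=b_e\,\bar\alpha\,b_{e'}\,\bar\alpha^{-1}.
\]
It is non-trivial and does not depend on the representative of $\alpha$, so $I$ is $P_v$-equivariant. Those papers compare $I(\alpha)$ with $2\alpha$ through hyperbolic lengths and intersection numbers. We need the comparison inside $\CC(G)$.

\begin{lem}\label{Arc}
Let $\alpha$ be an arc of $\Sigma_v$, and let $x,y\in X$ be the endpoints of a lift of $\bar\alpha$. For every test function $f$ and every $\eps>0$,
\[
\big|\,\|\iota_vI(\alpha)\|-2|x-y|\,\big|\le C,\qquad
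\big|(\iota_vI(\alpha))(f)-2\langle x,y\rangle_f\big|\le\eps|x-y|+C_{f,\eps},
\]
with constants independent of $\alpha$. In particular, only finitely many arcs satisfy a given bound on $\|\iota_vI(\alpha)\|$.
\end{lem}

\begin{proof}
We may discard finitely many arcs, so assume that the length $\ell$ of the orthogeodesic is large. We first work in $\widetilde\Sigma_v$, with hyperbolic distance $\rho$. Let $b$ and $b'$ be the translations along the boundary lines through $x$ and $y$ that correspond to $b_e$ and $b_{e'}$. Then $g=b'b$ represents $I(\alpha)$.

The points $x$ and $y$ are boundedly close to the feet of the orthogeodesic. The distances $\rho(x,bx)$ and $\rho(y,b'y)$ are bounded. A translation of length $t$ moves a point at distance $\ell$ from its axis by $2\operatorname{arsinh}(\cosh\ell\,\sinh(t/2))$. So $\rho(x,b'x)$ and $\rho(y,by)$ both equal $2\ell+O(1)$. It follows that
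\[
\rho(x,y),\ \rho(y,gx)=\ell+O(1),\qquad \rho(x,gx),\ \rho(y,gy)=2\ell+O(1).
\]
By the local-to-global principle, the sequence $\dots,x,y,gx,gy,\dots$ is uniformly aligned.

Since $b'y$ is close to $y$ and $b'x$ is close to $gx$, the $g$-periodic sequence $\dots,x,y,b'y,b'x,gx,\dots$ is uniformly aligned too. It remains so in $X$. Of its four steps, two are translates of the pair $\{x,y\}$ and the other two are bounded. Now apply Lemma \ref{Cut}.
\end{proof}

\subsection{The shape of an orbit}

Fix a multiclass $\gamma_0$, and put $d=d(\gamma_0)$. Its components are of three kinds.

A component that is conjugate into a rigid or cyclic vertex group is fixed by $P$. A component that is conjugate to a non-peripheral element of a surface group is represented by a closed curve in that surface; we choose one. Every other component is hyperbolic in $T$. By Bass--Serre theory it is represented by a loop
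\[
a_1\,c_{w_1}^{z_1}\,a_2\,c_{w_2}^{z_2}\cdots,
\]
where the $a_i$ are based arcs. This loop can be chosen \emph{reduced}: if one arc ends on $b_e$ and the next starts on the same $b_e$, then $m_e$ does not divide the exponent between them. The walls visited by a lift of a reduced loop are the successive cyclic vertices of a line in $T$.

Number the arcs of all these loops together as $a_1,\dots,a_n$. Let $a_{i^+}$ be the successor of $a_i$ in its loop, and let $r(i)$ be the weight of that loop. Suppose that $a_i$ ends on $b_{e_i}$ and $a_{i^+}$ starts on $b_{e_i'}$, so that $e_i,e_i'\in E_{w_i}$. Define
\[
\Delta:\R^E\to\R^n,\qquad\Delta(t)_i=m_{e_i'}t_{e_i'}-m_{e_i}t_{e_i},
\]
and put $U=\Delta(\R^E)$.

The kernel of $\Delta$ consists of the vectors for which $m_et_e$ is constant on each component of the graphs that define the $\tau_w$. Hence $U=\bigoplus_wU_w$, where $U_w$ involves only the coordinates with $w_i=w$, and $\dim U_w=\tau_w$.

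We identify two such systems of loops and curves if they differ by sliding powers of $b_e=c_w^{m_e}$ between arcs and exponents. We call an equivalence class a \emph{configuration}. Using standard representatives, a configuration is uniquely written as a pair $(A,z)$. Here $A$ is the ordered tuple of arcs and closed curves, and $z\in\Z^n$ lists the exponents.

The group $P$ fixes each $b_e$, so it acts on configurations and preserves reducedness. If $\xi_0$ is the configuration chosen for $\gamma_0$, with tuple $A^0$, then $\phi\xi_0=(\phi A^0,z(\phi))$, where
\begin{equation}\label{eq:z}
z(\phi)_i=z_i-m_{e_i}\,\omega^+(\phi a_i)+m_{e_i'}\,\omega^-(\phi a_{i^+}).
\end{equation}
Let $P'=\prod P'_v$, where each $P_v'$ has finite index in $P_v$, and put $\Omega=P'\xi_0$.

\begin{propo}\label{Shape}
There are a lattice $\Lambda$ of $U$ and a bounded map $\theta:P'A^0\to\Z^n$ such that
\[
\Omega=\{(A,\theta(A)+u)\mid A\in P'A^0,\ u\in\Lambda\}.
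\]
\end{propo}

\begin{proof}
For each $e$, choose one end on $b_e$ among those of $a_1,\dots,a_n$. Let $t_e(\phi)$ be its winding number after applying $\phi$, and put $t_e=0$ if there is no such end. Lemma \ref{Wind} and \eqref{eq:z} give $z(\phi)=\Delta(t(\phi))+O(1)$. So $z(\phi)$ stays within bounded distance of $U$.

Let $K<P'$ be the stabilizer of the ordered tuple $A^0$. For $\kappa\in K$ we have $\kappa a_i=b_e^{s}a_ib_{e'}^{-s'}$ for some integers $s,s'$. Then $\phi\kappa a_i=b_e^s(\phi a_i)b_{e'}^{-s'}$ for every $\phi\in P'$. So there is a map $\zeta:K\to\Z^n$, independent of $\phi$, with
\[
z(\phi\kappa)=z(\phi)+\zeta(\kappa).
\]
This identity shows that $\zeta$ is a homomorphism. It also shows that the fiber of $\Omega$ over $\phi A^0$ is $z(\phi)+\Lambda$, where $\Lambda=\zeta(K)$.

The group $\Lambda$ lies within bounded distance of the subspace $U$, so it is contained in $U$. It contains $\Delta(N\Z^E)$ for some $N\geq1$, because $K$ contains a finite index subgroup of the collar twists. Thus $\Lambda$ is a lattice of $U$. Each coset $z(\phi)+\Lambda$ is therefore within bounded distance of the origin, and we can choose $\theta(\phi A^0)$ in it with bounded norm.
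\end{proof}

Write $A_v$ for the part of $A$ that lies in $Y_v$. Then $P'A^0=\prod_vP_v'A^0_v$, and the factors with $v$ not active are single points.

For $v$ active, let $J(A_v)\in\CC(\Sigma_v)$ be the sum of the closed curves in $A_v$ and of the currents $\frac12I(\alpha)$ for the arcs $\alpha$ in $A_v$. Each term is multiplied by the weight of its component of $\gamma_0$. Put
\[
Z=\prod_{v\text{ active}}\CC(\Sigma_v)\times U,
\]
and give $\xi=(A,\theta(A)+u)\in\Omega$ the coordinates $\hat\xi=((J(A_v))_v,u)\in Z$.

We will twice use the following observation. All fibers of an equivariant map between two transitive actions of a group have the same cardinality.

\begin{theo}\label{Pieces}
Suppose that the active surfaces are orientable. Then $\mu_L=L^{-d}\sum_{\xi\in\Omega}\delta_{\hat\xi/L}$ converges weak* on $Z$ to a positive multiple $\mu$ of $\prod_v\Fm_{Thu}^{\Sigma_v}\times\mathrm{Leb}_U$.
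\end{theo}

\begin{proof}
Let $v$ be active. Since $\Sigma_v$ is not a pair of pants, it is filled by non-peripheral simple closed curves. Every arc $\alpha$ crosses one of them, and twisting about that curve shows that $P_v\alpha$ is infinite. By Lemma \ref{Arc}, $I$ is finite-to-one, so $I(\alpha)$ has infinite orbit and is not peripheral. Hence Theorem \ref{ES} applies to $J(A_v^0)$.

The map $J:P_v'A^0_v\to P'_vJ(A^0_v)$ is equivariant, and its fibers are finite by Lemma \ref{Arc}. They therefore all have the same size. It follows that
\[
L^{-h(\Sigma_v)}\sum_{A_v\in P'_vA^0_v}\delta_{J(A_v)/L}
\]
converges to a positive multiple of $\Fm_{Thu}^{\Sigma_v}$. Also, $L^{-\dim U}\sum_{u\in\Lambda}\delta_{u/L}$ converges to a Lebesgue measure on $U$. By Proposition \ref{Shape}, $\mu_L$ is exactly the product of these measures.
\end{proof}

\section{Proof of the main theorem}

We keep the notation of Section 3. Each $\xi\in\Omega$ determines a multiclass $\gamma(\xi)$, and this gives an equivariant surjection $\Omega\to P'\gamma_0$. We will compare the current of $\gamma(\xi)$ with $\Psi(\hat\xi)$, where
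\[
\Psi:Z\to\CC(G),\qquad\Psi((\lambda_v),u)=\sum_v\iota_v\lambda_v+\sum_{i=1}^nr(i)\,|u_i|\,\eta_{c_{w_i}} .
\]
The map $\Psi$ is continuous and homogeneous, and it vanishes only at the origin. Hence it is proper. The first step is to show that there is no cancellation between the pieces of a loop.

\begin{lem}\label{Aligned}
Write a loop of a configuration $\xi\in\Omega$ with standard representatives, and lift it to a bi-infinite path in $X$. Let $x_j$ and $y_j$ be the initial and final points of its $j$-th arc. The sequence $\dots,x_j,y_j,x_{j+1},y_{j+1},\dots$ is $R$-aligned, with $R$ independent of $\xi$.
\end{lem}

\begin{proof}
Let $\beta_j$ be the wall that contains $y_j$ and $x_{j+1}$. We claim that every geodesic from $\beta_{j-1}$ to $\beta_j$ passes uniformly close to both $x_j$ and $y_j$.

Suppose first that the $j$-th arc lies in a surface. Distinct boundary lines of $\widetilde\Sigma_v$ are a definite distance apart. So a hyperbolic geodesic between two of them passes uniformly close to both feet of their common perpendicular. Its image in $X$ is a uniform quasi-geodesic, and the claim follows from the Morse lemma.

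Suppose next that the arc lies in a rigid piece. Only finitely many such arcs occur in $\Omega$. For each of them the two walls have no common endpoint at infinity. So $(p|q)_{x_j}$ and $(p|q)_{y_j}$ are bounded for $p\in\beta_{j-1}$ and $q\in\beta_j$, which proves the claim.

Now let $p$ be a term of the sequence before $x_j$ or $y_j$, and let $q$ be a term after that point. Then $p\in\beta_i$ and $q\in\beta_l$ with $i\le j-1$ and $l\ge j$. The loop is reduced, so the walls occur in order along a line in $T$. Hence a geodesic $[p,q]$ meets both $\beta_{j-1}$ and $\beta_j$. By the claim, it passes uniformly close to $x_j$ and $y_j$.
\end{proof}

\begin{propo}\label{Glue}
For every test function $f$ and every $\eps>0$, there are constants $C$ and $C_{f,\eps}$ such that all $\xi\in\Omega$ satisfy
\begin{align}
\big|\,\|\eta_{\gamma(\xi)}\|-\|\Psi(\hat\xi)\|\,\big|&\le C,\label{eq:len}\\
\big|\eta_{\gamma(\xi)}(f)-\Psi(\hat\xi)(f)\big|&\le\eps\|\Psi(\hat\xi)\|+C_{f,\eps}.\label{eq:test}
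\end{align}
Moreover, the fibers of $\Omega\to P'\gamma_0$ all have the same finite size.
\end{propo}

\begin{proof}
Write $\xi=(A,z)$ with $z=\theta(A)+u$. The components fixed by $P$ contribute a constant current to $\eta_{\gamma(\xi)}$. The closed curves of $A$ contribute equally to $\eta_{\gamma(\xi)}$ and $\Psi(\hat\xi)$.

Consider one of the loops, representing $g\in G$. Its number of arcs does not depend on $\xi$. By Lemmas \ref{Cut} and \ref{Aligned}, summing over one period,
\[
\|g\|=\sum_j\big(|x_j-y_j|+|y_j-x_{j+1}|\big)+O(1).
\]
The same lemmas show that $\eta_g(f)$ equals $\sum_j\big(\langle x_j,y_j\rangle_f+\langle y_j,x_{j+1}\rangle_f\big)$, up to an error of at most $\eps\|g\|$ plus a constant. We examine the terms of these two sums.

If the $j$-th arc lies in a rigid piece, the pair $(x_j,y_j)$ contributes a bounded amount. If it is an arc $\alpha$ of $\Sigma_v$, Lemma \ref{Arc} replaces this pair by $\frac12\iota_vI(\alpha)$.

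Finally, $x_{j+1}=c^{z_i}y_j$ for the corresponding index $i$, where $c$ is conjugate to $c_{w_i}$ and generates the stabilizer of $\beta_j$. If $z_i=0$, the pair $(y_j,x_{j+1})$ contributes a bounded amount. Otherwise the sequence $(c^{lz_i}y_j)_{l\in\Z}$ is uniformly aligned, since walls are uniform quasi-geodesics. Lemma \ref{Cut} then replaces this pair by $|z_i|\eta_{c_{w_i}}$. Since $\theta$ is bounded, we may further replace $|z_i|$ by $|u_i|$.

Each replacement changes the length by a bounded amount, and this proves \eqref{eq:len}. Each changes the value on $f$ by at most a constant plus $\eps$ times the length of the piece. By \eqref{eq:len}, the total length of the pieces is $O(\|\Psi(\hat\xi)\|+1)$. This proves \eqref{eq:test} after rescaling $\eps$.

By Lemma \ref{Arc}, only finitely many $\xi$ satisfy a given bound on $\|\Psi(\hat\xi)\|$. So \eqref{eq:len} shows that the fibers of $\Omega\to P'\gamma_0$ are finite. By equivariance they have the same size.
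\end{proof}

\begin{theo}\label{Main}
Let $G$ be a torsion-free one-ended hyperbolic group whose JSJ surfaces are orientable, and let $\Gamma<\Out(G)$ have finite index. For every multiclass $\gamma_0$ there is $\Fc^\Gamma(\gamma_0)>0$ such that, in the weak* topology,
\[
\lim_{L\to\infty}\nu^\Gamma_{\gamma_0,L}=\Fc^\Gamma(\gamma_0)\cdot\Fm^\Gamma_{\gamma_0}.
\]
\end{theo}

\begin{proof}
The preimage of $\Gamma$ in $P$ has finite index, so it contains a product $P'$ as in Section 3. Let $\Gamma'$ be the image of $P'$. By (J3), it has finite index in $\Gamma$. We first prove the theorem for $\Gamma'$.

Let $k$ be the size of the fibers of $\Omega\to\Gamma'\gamma_0$, and let $H$ be a continuous function on $\CC(G)$ supported in $\{\|\cdot\|\le M\}$. Then
\[
k\int H\,d\nu^{\Gamma'}_{\gamma_0,L}-\int H\circ\Psi\,d\mu_L=\frac1{L^d}\sum_{\xi\in\Omega}\Big(H\big(\tfrac1L\eta_{\gamma(\xi)}\big)-H\big(\tfrac1L\Psi(\hat\xi)\big)\Big).
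\]
By \eqref{eq:len}, only configurations with $\|\Psi(\hat\xi)\|\le ML+C$ contribute. There are $O(L^d)$ of them, by Theorem \ref{Pieces} and the properness of $\Psi$.

For these configurations and large $L$, both arguments of $H$ lie in the compact set $\{\|\cdot\|\le M+1\}$. By \eqref{eq:test}, their difference tends to zero on each test function, uniformly in $\xi$. The function $H$ is uniformly continuous on this compact set for the weak* uniform structure. So the right-hand side tends to zero. Since $H\circ\Psi$ has compact support, Theorem \ref{Pieces} gives
\[
\lim_{L\to\infty}\nu^{\Gamma'}_{\gamma_0,L}=k^{-1}\Psi_*\mu .
\]

To identify this limit, recall that $U=\bigoplus U_w$. The coefficient of $\eta_{c_w}$ in $\Psi$ is $\sum_{w_i=w}r(i)|u_i|$, which is a norm on $U_w$. A norm on a space of dimension $\tau_w>0$ pushes Lebesgue measure forward to a positive multiple of $s^{\tau_w-1}ds$. Hence $\Psi_*\mu$ is a positive multiple of $\Fm_{\gamma_0}$.

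The orbit $\Gamma\cdot\gamma_0$ is a finite disjoint union of $\Gamma'$-orbits, all with exponent $d$. Applying the above to each of them, we see that $\nu^\Gamma_{\gamma_0,L}$ converges to a positive combination of the measures $\Fm_\gamma$ with $\gamma\in\Gamma\cdot\gamma_0$. The limit is $\Gamma$-invariant, and $\Gamma$ permutes these finitely many measures transitively. Averaging over this finite permutation group shows that the limit is a positive multiple of their sum $\Fm^\Gamma_{\gamma_0}$.
\end{proof}

\begin{rmq}
The proof only requires the surfaces that are active for $\gamma_0$ to be orientable.
\end{rmq}

\section{Applications to counting problems}

We now deduce the counting results announced in the introduction.

\subsection{Counting conjugacy classes}

\begin{cor}\label{Count}
Let $G$, $\Gamma$ and $\gamma_0$ be as in Theorem \ref{Main}. For every positive, continuous and homogeneous function $F$ on $\CC(G)$,
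\[
\lim_{L\to\infty}\frac{\#\{\gamma\in\Gamma\cdot\gamma_0\mid F(\eta_\gamma)\le L\}}{L^{d(\gamma_0)}}=\Fc^\Gamma(\gamma_0)\cdot\Fm^\Gamma_{\gamma_0}(\{F\le1\})\in(0,\infty).
\]
The limit also exists and is positive for the word length in any finite generating set, and for the translation length in any geometric action.
\end{cor}

\begin{proof}
We argue as for surfaces \cite{ES}. The quotient on the left is $\nu^\Gamma_{\gamma_0,L}(\{F\le1\})$, and the set $\{F\le1\}$ is compact. The limit measure is non-zero, locally finite and homogeneous. So it gives this set finite positive mass, and it gives $\{F=1\}$ mass zero. Theorem \ref{Main} now yields the formula.

Translation length differs from stable length by a bounded amount. So does the minimal word length in a conjugacy class, for the action on the Cayley graph. Replacing $L$ by $L+O(1)$ does not change the limit.
\end{proof}

\begin{rmq}
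If $F$ is linear, for instance a stable length, integrating $e^{-F}$ gives
\[
\Fm_\gamma(\{F\le1\})=\frac1{d(\gamma)!}\prod_{v\text{ active}}h(\Sigma_v)!\;\Fm_{Thu}^{\Sigma_v}(\{F\circ\iota_v\le1\})\prod_{w:\,\tau_w>0}\frac{(\tau_w-1)!}{F(\eta_{c_w})^{\tau_w}} .
\]
\end{rmq}

\subsection{Counting automorphisms}

Let $X$ and $X'$ be any two spaces with geometric actions of $G$, and let $S$ be a finite generating set. For $\Phi\in\Out(G)$ represented by $\phi$, put
\[
|\Phi|_S=\inf_{x\in X}\max_{s\in S}|x-\phi(s)x|,\qquad \Dil(\Phi)=\sup_{g\ne1}\frac{\|\phi(g)\|_X}{\|g\|_{X'}} .
\]
If $X$ is the Cayley graph of $S$, then $|\Phi|_S$ differs by a bounded amount from $\min_{\phi\in\Phi}\max_{s\in S}|\phi(s)|_S$. If $X$ and $X'$ come from hyperbolic metrics on a closed surface, then $\log\Dil$ is a Thurston distance. In that case the second count below is due to Rafi and Souto \cite{RS}. Recall that
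\[
D(G)=\sum_{v\text{ surface}}h(\Sigma_v)+|E|-|W|.
\]

\begin{theo}\label{Auto}
Let $G$ and $\Gamma$ be as in Theorem \ref{Main}. The limits
\[
\lim_{L\to\infty}\frac{\#\{\Phi\in\Gamma\mid|\Phi|_S\le L\}}{L^{D(G)}}\qquad\text{and}\qquad\lim_{L\to\infty}\frac{\#\{\Phi\in\Gamma\mid\Dil(\Phi)\le L\}}{L^{D(G)}}
\]
exist and lie in $(0,\infty)$.
\end{theo}

\begin{proof}
Write $D=D(G)$. Breuillard and Fujiwara \cite[Theorem 1.4]{BF} proved that there is a constant $K$, depending only on the hyperbolicity constant of $X$, such that
\begin{equation}\label{eq:BF}
|\Phi|_S-K\le\max_{s,t\in S}\max\big\{\|\phi(s)\|_X,\tfrac12\|\phi(st)\|_X\big\}\le|\Phi|_S .
\end{equation}
Let $\gamma_0=(g_1,\dots,g_k)$ list the non-trivial elements among the $s$ and $st$, with arbitrary positive weights $r=(r_1,\dots,r_k)$. The action on $X$ is proper and cocompact, so only finitely many $\Phi$ satisfy a given bound on $|\Phi|_S$. By \eqref{eq:BF}, the stabilizer of $\gamma_0$ in $\Out(G)$ is finite.

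We claim that $d(\gamma_0)=D$. If a surface vertex $v$ were not active, $P_v$ would fix $\gamma_0$. But $P_v$ has infinite image in $\Out(G)$, so every surface vertex is active. The twists in $\Z^E\cap\ker\Delta$ also fix $\gamma_0$, so they have finite image in $\Out(G)$. By (J3), this gives $\dim\ker\Delta\le|W|$. The opposite inequality is clear from the description of $\ker\Delta$. Hence $\sum\tau_w=|E|-|W|$, and the claim follows.

We now need the joint distribution of the lengths $\|\Phi g_j\|_X$. For multicurves on surfaces, such distributions are studied in \cite{ES3}. Here we use Laplace transforms. Consider the measures
\[
\vartheta_L=L^{-D}\sum_{\Phi\in\Gamma}\delta_{\frac1L(\|\Phi g_1\|_X,\dots,\|\Phi g_k\|_X)}
\]
on $[0,\infty)^k$. By Corollary \ref{Count}, for each $r\in(0,\infty)^k$ there is $c(r)>0$ such that
\[
N_r(L):=\#\Big\{\Phi\in\Gamma\ \Big|\ \sum r_j\|\Phi g_j\|_X\le L\Big\}\sim c(r)L^D .
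\]
By dominated convergence,
\[
\int e^{-r\cdot x}\,d\vartheta_L(x)=L^{-D}\int_0^\infty e^{-t}N_r(tL)\,dt\ \longrightarrow\ D!\,c(r).
\]
In particular, the family $(\vartheta_L)_{L\ge1}$ is bounded on compact sets. The bound at $r/2$ controls the tails of the integral at $r$. So every accumulation point as $L\to\infty$ has Laplace transform $D!\,c(r)$.

Laplace transforms determine measures. Hence $\vartheta_L$ converges to a non-zero Radon measure, which is necessarily homogeneous of degree $D$. The middle term of \eqref{eq:BF} is a norm of the vector $(\|\Phi g_j\|_X)_j$. The first limit now follows as in the proof of Corollary \ref{Count}.

For the second limit, fix $o'\in X'$ and $a>0$ such that the orbit $Go'$ is $a$-dense. For $R>2a$, let $S_R=\{s\in G\mid|o'-so'|\le R\}$. Subdividing a geodesic writes $g^n$ as a product of at most $|o'-g^no'|/(R-2a)+1$ elements of $S_R$. Thus $S_R$ generates $G$, and
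\[
(R-2a)\,\|\phi(g)\|_X\le|\Phi|_{S_R}\,\|g\|_{X'} .
\]
Combining this with \eqref{eq:BF} gives
\[
(R-2a)\Dil(\Phi)\le|\Phi|_{S_R}\le R\Dil(\Phi)+K .
\]
Let $c_R$ be the first limit for $S=S_R$. The lower and upper limits of the second quotient lie between $c_R(R-2a)^D$ and $c_RR^D$. They are therefore positive and finite, and letting $R\to\infty$ shows that they are equal.
\end{proof}

\subsection{Counting in arbitrary torsion-free hyperbolic groups}

We finish by separating polynomial from exponential growth. Dente-Byron and Perin \cite{DP} use this contrast for particular orbits in their study of homogeneity. We exclude $\Z$, whose orbits are finite, and $F_2$, which is covered by Theorem \ref{ES} for the one-holed torus.

\begin{theo}\label{Dicho}
Let $G$ be a torsion-free hyperbolic group that is not free of rank at most two, and let $g\ne1$. Fix a word metric. Let $N(L)$ be the number of conjugacy classes of length at most $L$ in the $\Out(G)$-orbit of $g$.
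\begin{enumerate}
\item If $g$ lies in a one-ended free factor $H$ of $G$, possibly $G$ itself, then $N(L)$ is bounded by a polynomial. If the JSJ surfaces of $H$ are orientable, then $N(L)\sim cL^{d}$ with $c>0$, where $d$ is the exponent \eqref{eq:d} of $g$ in $H$.
\item Otherwise there is $a>0$ such that $N(L)\ge e^{aL}$ for all large $L$.
\end{enumerate}
\end{theo}

\begin{proof}
Write the Grushko decomposition of $G$ as a free product of one-ended groups $H_i$ and infinite cyclic groups.

(1) Automorphisms permute the conjugacy classes of the $H_i$. Every automorphism of an $H_i$, and every isomorphism between two of them, extends to $G$. Also, non-trivial elements of the factors are conjugate in $G$ only if they are conjugate in one factor. So the orbit of $g$ is a disjoint union of copies of $\Out(H)\cdot g$, one in each $H_i$ isomorphic to $H$.

Each $H_i$ is quasiconvex, so the stable word length of $G$ pulls back to a positive, continuous and homogeneous function on $\CC(H_i)$. In the orientable case, Corollary \ref{Count} finishes the proof.

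In general, (J3) reduces the polynomial bound to a single $P$-orbit in $H$. Propositions \ref{Shape} and \ref{Glue} do not use orientability. They bound the count by $O(L^{\dim U})$ times the product, over the active $v$, of the number of $A_v\in P_vA_v^0$ for which $J(A_v)$ has hyperbolic length $O(L)$. The map $J$ has finite fibers of constant size on this orbit, so it is enough to count the multicurves $J(A_v)$. Their peripheral components, if any, are fixed and can be ignored.

If $\Sigma_v$ is orientable, Theorem \ref{ES} gives a polynomial bound. If it is not, pass to the orientation cover, which is not a pair of pants. Mapping classes lift to orientation-preserving ones, and a multicurve is determined by its preimage. So Theorem \ref{ES}, applied in the cover, again gives a polynomial bound.

(2) In this case there are at least two factors. If $g$ is conjugate into a cyclic factor $\langle t\rangle$, apply an automorphism $t\mapsto tb$, where $b\neq1$ lies in another factor. We may thus assume that the cyclically reduced form of $g$ involves two different factors.

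There is then a splitting $G=G_1*G_2$ with $G_1$ non-elementary and $g$ conjugate into neither $G_1$ nor $G_2$. Indeed, if there are at least three factors, take for $G_2$ one that appears in $g$. If there are two, one of them is one-ended because $G\not\cong F_2$, and we take it as $G_1$.

Up to conjugacy, $g=u_1v_1\cdots u_nv_n$ with $n\ge1$, $u_i\in G_1\setminus\{1\}$ and $v_i\in G_2\setminus\{1\}$. For $b\in G_1$, let $\phi_b$ be the automorphism that conjugates $G_1$ by $b$ and fixes $G_2$. The word for $\phi_b(g)$ is again cyclically reduced. So its conjugacy class determines $bu_1b^{-1}$ up to $n$ possibilities.

The centralizer of $u_1$ is cyclic and undistorted. Hence each conjugacy class arises from only $O(R)$ elements $b$ in the ball of radius $R$ of $G_1$. This ball grows exponentially, while the classes $\phi_b(g)$ have length $O(R)$. The lower bound follows.
\end{proof}

\begin{thebibliography}{99}

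\bibitem{Bell} N. Bell, \emph{Counting arcs on hyperbolic surfaces}, Groups Geom. Dyn. 17 (2023); arXiv:2011.13969.

\bibitem{Bon} F. Bonahon, \emph{Geodesic currents on negatively curved groups}, in: Arboreal Group Theory, MSRI Publ. 19, Springer, 1991.

\bibitem{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{BF} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier 71 (2021); arXiv:1804.00748.

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{CHHL} R. Coulon, A. Hilion, C. Horbez and G. Levitt, \emph{PolExp growth for automorphisms of toral relatively hyperbolic groups}, arXiv:2512.05569.

\bibitem{DP} A. Dente-Byron and C. Perin, \emph{Homogeneity of torsion-free hyperbolic groups}, arXiv:1907.03264.

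\bibitem{EPS} V. Erlandsson, H. Parlier and J. Souto, \emph{Counting curves, and the stable length of currents}, J. Eur. Math. Soc. 22 (2020); arXiv:1612.05980.

\bibitem{ES} V. Erlandsson and J. Souto, \emph{Mirzakhani's Curve Counting and Geodesic Currents}, Progress in Math. 345, Birkh\"auser, 2022.

\bibitem{ES2} V. Erlandsson and J. Souto, \emph{Counting curves on orbifolds}, arXiv:2012.14018.

\bibitem{ES3} V. Erlandsson and J. Souto, \emph{On the distribution of the components of multicurves of given type}, arXiv:2403.18544.

\bibitem{Gen} M. Gendulphe, \emph{What's wrong with the growth of simple closed geodesics on nonorientable hyperbolic surfaces}, preprint, 2017.

\bibitem{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. 169 (2007).

\bibitem{Lev} G. Levitt, \emph{Automorphisms of hyperbolic groups and graphs of groups}, Geom. Dedicata 114 (2005); arXiv:math/0212088.

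\bibitem{Mag} M. Magee, \emph{Counting one-sided simple closed geodesics on Fuchsian thrice punctured projective planes}, Int. Math. Res. Not. (2020).

\bibitem{Mir1} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

\bibitem{Mir2} M. Mirzakhani, \emph{Counting mapping class group orbits on hyperbolic surfaces}, arXiv:1601.03342.

\bibitem{PW} D. Puder and C. Wu, \emph{Growth of primitive elements in free groups}, J. Lond. Math. Soc. 90 (2014).

\bibitem{RS} K. Rafi and J. Souto, \emph{Geodesic currents and counting problems}, Geom. Funct. Anal. 29 (2019).

\bibitem{Sela} Z. Sela, \emph{Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II}, Geom. Funct. Anal. 7 (1997).

\bibitem{Trin} M. Trin, \emph{Counting arcs of the same type}, arXiv:2306.07573.

\end{thebibliography}

\end{document}
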